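\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sA}{\mathcal A}
\newcommand{\sH}{\mathcal H}
\newcommand{\sP}{\mathcal P}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fM}{\mathfrak M}
\newcommand{\E}{\mathsf E}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Scat}{Scat}
\DeclareMathOperator{\BPS}{BPS}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
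\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\title[Lefschetz property and strong positivity]{The Lefschetz property and skew-symmetrizable strong positivity for quantum theta bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Davison and Mandel that the quantum theta functions of a skew-symmetric cluster algebra have coefficients of Lefschetz type. We also extend their strong positivity theorem to skew-symmetrizable quantum cluster algebras, of any rank, whose symmetrizer consists of powers of one prime. This is sharp: strong positivity holds for all seeds with lacing number $\ell$ if and only if $\ell$ is a prime power. Quantum Laurent positivity for these algebras follows. Both theorems rest on a two-wall scattering formula which is functorial in graded super vector spaces attached to the walls.
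\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gross--Hacking--Keel--Kontsevich \cite{GHKK} constructed theta functions for skew-symmetrizable cluster algebras and showed that their Laurent coefficients and structure constants are non-negative. Davison and Mandel \cite[Thm.~1.1]{DM} proved the quantum version of this for skew-symmetric seeds. Their theorem leaves two questions open. The first is their main conjecture, that the Laurent coefficients are characters of $\SL_2$. The second is how much positivity survives without skew-symmetry, where counterexamples are known already in rank two.

We prove the conjecture in full. For the second question, we determine exactly which lacing numbers guarantee strong positivity.

\subsection{Main results}

Let $L$ be a lattice with a skew-symmetric form $\omega$ taking values in $\frac1D\Z$, and put $\Z_t=\Z[t^{\pm1/D}]$. The quantum torus has basis $\{z^m\}_{m\in L}$ and product $z^mz^{m'}=t^{\omega(m,m')}z^{m+m'}$. An element of $\Z_t$ is \textbf{positive} if its coefficients lie in $\N=\Z_{\ge0}$, and \textbf{bar-invariant} if it is fixed by $t\mapsto t^{-1}$. Write
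\[
(a)_t=t^a-t^{-a},\qquad [a]_t=(a)_t/(1)_t .
\]
A Laurent polynomial has \textbf{Lefschetz type} if it is a finite sum of polynomials $[a]_t$ with $a\ge1$.

By a \textbf{seed} $S$ we mean $(L,\omega)$ together with linearly independent vectors $v_1,\dots,v_s\in L$ and positive integers $d_1,\dots,d_s$ such that
\[
0\neq\omega(v_i,L)\subset d_i\Z\quad\text{for each } i.
\]
Its exchange matrix $b_{ij}=\omega(v_i,v_j)/d_i$ is skew-symmetrized by the $d_i$. We call $S$ \textbf{skew-symmetric} if every $d_i$ is $1$, and \textbf{connected} if the graph with an edge for each nonzero $b_{ij}$ is connected. The \textbf{lacing number} of $S$ is
\[
\ell(S)=\lcm(d_1,\dots,d_s)/\gcd(d_1,\dots,d_s).
\]
An \textbf{$\sA$-seed} is a seed with $L=\Z^N$, $N\geq s$, and $\omega(v_i,m)=d_im_i$ for all $m\in L$. This is a compatible pair in the sense of \cite{BZ}, with $t=q^{1/2}$ and with the $v_i$ as the columns of the extended exchange matrix. (The sign of $\omega$ is opposite in \cite{DM}, which amounts to inverting $t$.) The quantum $\mathcal X$-algebras arise from seeds in which the $v_i$ form part of a basis of $L$.

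A seed determines a consistent scattering diagram $\fD_S$, whose incoming walls carry the quantum dilogarithms $\Psi_{t^{d_i}}(z^{v_i})$, cf.\ \cite[Rmk.~4.4]{DM}. This in turn determines theta functions $\vartheta_p$ for $p\in L$. Each generic point $\sQ\in L_\R$ gives a chart, and we write
\[
\vartheta_{p,\sQ}=z^p+\sum_{v}c_{p,v,\sQ}(t)\,z^{p+v},\qquad
\vartheta_{p_1}\vartheta_{p_2}=\sum_{p}\alpha(p_1,p_2;p)\,\vartheta_p ,
\]
where $v$ runs over the nonzero $\N$-linear combinations of the $v_i$. The theta basis is \textbf{strongly positive} if every $\alpha(p_1,p_2;p)$ is positive. A nonzero element is \textbf{universally positive} if its coefficients are positive in every chart, and is \textbf{atomic} if in addition it is not a sum of two universally positive elements.

Our first theorem is \cite[Conj.~1.4]{DM}.

\begin{thm}\label{thm:Lef}
For every skew-symmetric seed, all the coefficients $c_{p,v,\sQ}(t)$ have Lefschetz type.
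\end{thm}

Each of these polynomials is even or odd by \cite[Prop.~3.11]{DM}, so the theorem says that it is symmetric and unimodal. We also prove the stronger conjectures \cite[Conj.~2.17 and 3.13]{DM}, which allow arbitrary Lefschetz type polynomials on the incoming walls.

In the next statement, $1$ counts as a prime power.

\begin{thm}\label{thm:prime}
Let $S$ be a seed for which $\ell(S)$ is a prime power.
\begin{enumerate}
\item Every $c_{p,v,\sQ}(t)$ is a bar-invariant element of $\N[t^{\pm1}]$. In each chart, the theta functions form a topological $\Z_t$-basis of the completed quantum torus.
\item The theta basis is strongly positive.
\item Up to powers of $t^{1/D}$, the theta functions are exactly the atomic elements.
\item If $S$ is an $\sA$-seed, then the theta functions include all quantum cluster monomials, and they specialize at $t=1$ to the theta functions of \cite{GHKK}.
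\end{enumerate}
Conversely, if $\ell$ is not a prime power, then some $\sA$-seed with $\ell(S)=\ell$ has a theta basis which is not strongly positive.
\end{thm}

The converse comes from an obstruction which applies to individual seeds.

\begin{thm}\label{thm:chain}
Let $S$ be a connected $\sA$-seed.
\begin{enumerate}
\item If the theta basis is strongly positive, then the $d_i$ are totally ordered by divisibility.
\item Suppose that $\lcm(d_1,\dots,d_s)$ divides every $\omega(v_i,v_j)$. If the $d_i$ are totally ordered by divisibility, then conclusions (1)--(4) of Theorem \ref{thm:prime} hold.
\end{enumerate}
\end{thm}

Walls coming from different connected components commute, so there is no loss in treating connected seeds. Theorems \ref{thm:prime} and \ref{thm:chain} do not settle every individual seed. What remains is the following statement, which we have not been able to prove. The first open case has $\{d_1,\dots,d_s\}=\{1,6\}$ and $s\ge3$.

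\begin{conj}\label{conj:chain}
The theta basis is strongly positive whenever the $d_i$ are totally ordered by divisibility.
\end{conj}

\subsection{The cluster atlas}

For an $\sA$-seed as in Theorem \ref{thm:prime}, each quantum cluster is one of the charts (Proposition \ref{prop:cluster}). This gives new cases of quantum Laurent positivity.

\begin{cor}\label{cor:Laurent}
In a skew-symmetrizable quantum cluster algebra whose lacing number is a prime power, every quantum cluster monomial has positive coefficients in every quantum cluster.
\end{cor}

There is no restriction on the rank or the mutation type. For instance, the seeds attached in \cite{BZ} to double Bruhat cells of simple algebraic groups have $\ell\le3$, so Theorem \ref{thm:prime} and Corollary \ref{cor:Laurent} apply to them in every Lie type.

\subsection{Earlier work}

The Lefschetz property was known for cluster monomials in cluster charts \cite{Dav18}, and for acyclic seeds \cite[Thm.~1.5]{DM}, the latter by way of \cite{MR}. For general seeds, \cite{DM} proves a weaker ``pre-Lefschetz'' property. The problem is recorded as open in Davison's survey \cite[Conj.~3.12]{Dav26}.

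Lee--Li--Rupel--Zelevinsky \cite{LLRZ} found rank two quantum greedy elements with negative coefficients, for example when $(d_1,d_2)=(2,3)$. The corresponding failure for theta functions is \cite[Prop.~2.9]{CFM}, and Nakanishi \cite{Nak} proved nonpositivity of wall functions for a class of non-skew-symmetric diagrams. Theorem \ref{thm:chain}(1) transports this rank two phenomenon along a path in the quiver.

The closest positive result is due to Tang \cite{T1}, who proved that rank two quantum greedy elements are universally positive when $d_1\mid d_2$. His argument contains the rank two case of Theorem \ref{thm:chain}(2). He splits one quantum dilogarithm into several copies of the other, proves Schur positivity in the resulting variables from the equivariance of the PBW isomorphism of \cite{DMe}, and then applies a divisibility property of Schur polynomials. We use these three ideas as well. To iterate them in higher rank we need a formula which is functorial in \emph{both} walls and allows both parities, and for Theorem \ref{thm:Lef} it must also respect hard Lefschetz.

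Tang \cite{T2} has also proved quantum Laurent positivity in rank three for all symmetrizers, using a mutation-acyclic theorem from a companion manuscript. Those results and Corollary \ref{cor:Laurent} do not contain one another. A further preprint of Tang, on finite quantum theta functions for skew-symmetrizable seeds, is cited in \cite{FL}; we have not been able to consult it.

\subsection{Scattering from equivariant DT theory}

As in \cite{GHKK,DM}, we show that a suitable class of wall functions is preserved when two walls meet. The approach of \cite{DM} encodes the two incoming functions in a quiver, and no quiver is known which does this for general Lefschetz type polynomials while keeping the moduli spaces projective.

We instead attach to each wall a graded super vector space $V$ and a positive integer $h$, called its level. When walls of equal level with spaces $V_1$ and $V_2$ meet, we show that the outgoing wall of bidegree $(a,b)$ has the space
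\[
\big(H_{a,b}\otimes V_1^{\otimes a}\otimes V_2^{\otimes b}\big)^{S_a\times S_b}.
\]
Here $H_{a,b}$ is the intersection cohomology of a projective moduli space of quiver representations with dimension one at every vertex, and it does not depend on $V_1$ or $V_2$. This is an equivariant form of the abelianization of wall-crossing in \cite{MPS,MoR}.

Hard Lefschetz makes $H_{a,b}$ an $\SL_2$-module, and Theorem \ref{thm:Lef} follows. If the levels are $h$ and $mh$, we raise the first to $mh$ at the cost of an $m$-dimensional tensor factor. The resulting action of $\GL_m$ lets us lower the outgoing level to $\gcd(a,m)h$. When only one prime is involved, any two levels produced in this way are comparable under divisibility, so the process can be repeated.

\subsection{Logical structure of the paper}

The main result on scattering diagrams is Theorem \ref{thm:scat}. We state it in \S\ref{sec:scat} and deduce the theorems above from it in \S\ref{sec:theta} and \S\ref{sec:cluster}. Its proof is postponed: \S\ref{sec:red} reduces it to two walls, \S\ref{sec:DT} proves the two-wall formula, and \S\ref{sec:two} applies that formula. Only \S\ref{sec:DT} uses Donaldson--Thomas theory.

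\section{Quantum scattering diagrams}\label{sec:scat}

\subsection{Walls and consistency}\label{sec:walls}

We follow the conventions of \cite[\S2.3]{DM}. Let $v_1,\dots,v_s\in L$ lie in a strongly convex cone and satisfy $0\ne\omega(v_i,L)\subset\Z$. They need not be linearly independent. For $n\in\N^s$ put $v_n=\sum n_iv_i$ and $|n|=\sum n_i$, and let $L^+=\{v_n: n\neq0\}$. We work in the group of series $1+\sum_{v\in L^+}a_vz^v$ with $a_v\in\Q(t)$. Working \textbf{to order $k$} means discarding all $z^{v_n}$ with $|n|>k$.

Write $v^\perp=\{x\in L_\R:\omega(v,x)=0\}$. A \textbf{wall} is a pair $(\fd,f(z^v))$, where $v\in L^+$, $f\in1+x\Q(t)[[x]]$, and $\fd$ is a rational polyhedral cone spanning the hyperplane $v^\perp$. It is \textbf{incoming} if $v\in\fd$, and \textbf{outgoing} otherwise. A scattering diagram is a collection of walls which is finite to each order.

A path crossing a wall from the side $\omega(v,\cdot)>0$ picks up the factor $f(z^v)$, and a path crossing the other way picks up its inverse. Later factors are multiplied on the left. A diagram is \textbf{consistent} if these path-ordered products depend only on the endpoints, and two diagrams are \textbf{equivalent} if they have the same path-ordered products. Given
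\begin{equation}\label{eq:Din}
\fD_{\mathrm{in}}=\{(v_i^\perp,f_i(z^{v_i})):i=1,\dots,s\},
\end{equation}
one can add outgoing walls to obtain a consistent diagram $\Scat(\fD_{\mathrm{in}})$. It is unique up to equivalence, and the same holds to each finite order \cite[Thm.~2.13]{DM}.

\subsection{Facets and joints}\label{sec:local}

In this subsection we assume that the linear forms $\omega(v_i,\cdot)$ are linearly independent, as they are for an $\sA$-seed. We record some standard properties of $\Scat(\fD_{\mathrm{in}})$, working to a fixed order $k$.

The hyperplanes $v_n^\perp$ with $0<|n|\le k$ cut $L_\R$ into cells. We call the cells of codimension $0$, $1$ and $2$ \textbf{chambers}, \textbf{facets} and \textbf{joints}. By consistency, each facet $F\subset v_n^\perp$ carries a single function $g_F$, namely the path-ordered product between the two adjacent chambers. It involves only exponents on the ray through $v_n$.

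\begin{enumerate}
\item[(F1)] If $n$ is supported on a subset of $\{1,\dots,s\}$, then the functions on $v_n^\perp$ are those of the diagram generated by that subset of the initial walls. To see this, set all monomials involving the other indices to zero and use uniqueness.

\item[(F2)] Let $x$ lie in a joint $J$. The $v_n$ with $|n|\le k$ and $J\subset v_n^\perp$ span a plane. Suppose that $\omega$ is nonzero on this plane, which is then transverse to $J$. Choose vectors $u_1,\dots,u_l$, one on each of the rays through these $v_n$, with $\omega(u_i,u_j)>0$ for $i<j$. Let $g_j^\pm$ be the function on the facet containing $x\pm\varepsilon u_j$ for small $\varepsilon>0$. Consistency around $J$ reads
\begin{equation}\label{eq:joint}
g_1^+g_2^+\cdots g_l^+=g_l^-\cdots g_2^-g_1^- .
\end{equation}
By induction on the order, a product of this shape determines its factors.

\item[(F3)] For general $x\in v_n^\perp$, the half-line $x+\R_{\ge0}v_n$ lies in $v_n^\perp$ and avoids all cells of codimension at least three. It crosses finitely many joints. Each is as in (F2), because a hyperplane $v_{n'}^\perp$ crossed by the half-line has $\omega(v_{n'},v_n)\ne0$. A wall containing the far end of the half-line contains $v_n$, so is incoming. The last facet therefore carries $f_i(z^{v_i})$ if $v_n^\perp=v_i^\perp$, and carries $1$ otherwise.
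\end{enumerate}

\subsection{Dilogarithms attached to super vector spaces}

By a \textbf{space} we mean a finite-dimensional $\Z$-graded super vector space $V=V_{\bar0}\oplus V_{\bar1}$ over $\C$. Parity and degree are independent, and the Koszul sign rule always refers to parity. In particular $\Sym V$ is symmetric on $V_{\bar0}$ and exterior on $V_{\bar1}$. Let $\chi_t(V)=\sum_j\dim(V^j)t^j$, with no signs, and put
\[
\psi_k(V)=\chi_{t^k}(V_{\bar0})+(-1)^{k-1}\chi_{t^k}(V_{\bar1}).
\]
Then $\psi_k$ is additive and multiplicative, and
\begin{equation}\label{eq:Sym}
\sum_{j\ge0}\chi_t(\Sym^jV)\,x^j=\exp\sum_{k\ge1}\frac{\psi_k(V)}{k}x^k .
\end{equation}
The dilogarithm of $V$ at \textbf{level} $h\in\Z_{\geq1}$ is
\[
\E_h(V;x)=\exp\sum_{k\ge1}\frac{\psi_k(V)}{k\,(hk)_t}\,x^k .
\]
Let $U_{m,h}$ be the even space with $\chi_t(U_{m,h})=[m]_{t^h}$. Since $\psi_k(U_{m,h})=(mhk)_t/(hk)_t$, we have
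\begin{equation}\label{eq:level}
\E_h(V;x)=\E_{mh}(V\otimes U_{m,h};x).
\end{equation}

Let $\Pi$ be an odd line in degree zero. Then $\E_h(\Pi;x)$ is the quantum dilogarithm $\Psi_{t^h}(x)$. For a seed $S$, the diagram $\fD_S$ is $\Scat(\fD_{\mathrm{in}})$ with $f_i(x)=\E_{d_i}(\Pi;x)$.

For $P\in\N[t^{\pm1}]$, the plethystic exponential of \cite[\S2.4]{DM} is
\begin{equation}\label{eq:DME}
\mathbb E(-P(t)x)=\E_1(V;x),
\end{equation}
where $\chi_t(V)=P$ and $V^j$ has parity $j+1$. Indeed, for $P=t^j$ both sides equal $\prod_{i\ge1}(1+t^{j+2i-1}x)^{-1}$ if $j$ is even, and $\prod_{i\ge1}(1-t^{j+2i-1}x)$ if $j$ is odd.

\begin{lem}\label{lem:Ad}
Suppose that $\omega(v,m)=\epsilon rh$ with $\epsilon=\pm1$ and $r\in\N$. Then
\[
\Ad_{\E_h(V;z^v)^\epsilon}(z^m)=\sum_{j\ge0}\chi_t\big(\Sym^j(V\otimes U_{r,h})\big)\,z^{m+jv}.
\]
\end{lem}

\begin{proof}
Put $e=\omega(v,m)$. Since $z^{av}z^mz^{bv}=t^{(a-b)e}z^{m+(a+b)v}$, any series $f$ with constant term $1$ satisfies
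\begin{equation}\label{eq:Ad}
\Ad_{f(z^v)}(z^m)=\sum_jc_jz^{m+jv},\qquad\text{where}\quad\sum_jc_jx^j=\frac{f(t^ex)}{f(t^{-e}x)}.
\end{equation}
For $f=\E_h(V;\cdot)^\epsilon$, the logarithm of this quotient is $\sum_k\psi_k(V\otimes U_{r,h})x^k/k$. Now apply \eqref{eq:Sym}.
\end{proof}

\subsection{Main result for scattering diagrams}

\begin{thm}\label{thm:scat}
In each of the following cases, and to every finite order, the given diagram is equivalent to a finite diagram whose wall functions have the stated form.
\begin{enumerate}
\item The diagram is $\Scat(\fD_{\mathrm{in}})$, where $f_i(x)=\mathbb E(-P_i(t)x)$ and each $P_i$ has Lefschetz type. The wall functions are $\mathbb E(-P(t)z^v)$ with $P$ of Lefschetz type.
\item The diagram is $\fD_S$, where $\ell(S)$ is a prime power. The wall functions are $\E_h(V;z^v)$ with $\omega(v,L)\subset h\Z$.
\item The diagram is $\fD_S$, where the $d_i$ are totally ordered by divisibility and the largest of them divides every $\omega(v_i,v_j)$. The wall functions are as in (2).
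\end{enumerate}
\end{thm}

The proof is completed in \S\ref{sec:two}.

Part (1) gives \cite[Conj.~2.17]{DM}, which asks for a single representative valid to all orders. Indeed, a commuting product $\prod_v\mathbb E(-P_v(t)z^v)$ determines the $P_v$ recursively, as one sees by taking logarithms. So for each $v\in L^+$ we may choose an order to which $z^v$ survives, and keep the walls with exponent $v$ from the finite diagram of that order. Together these walls represent $\Scat(\fD_{\mathrm{in}})$.

\section{Broken lines and theta bases}\label{sec:theta}

\subsection{Definitions and basic properties}

Fix $\fD=\Scat(\fD_{\mathrm{in}})$. A \textbf{broken line} with ends $(p,\sQ)$ is a piecewise straight path which comes in from infinity and ends at the generic point $\sQ$. Each segment carries a monomial $cz^m$ and has velocity $-m$, and the first monomial is $z^p$. At a bend, the new monomial is a term of $\Ad_g(cz^m)$, where $g$ is the factor picked up from the walls there. A wall $(\fd,f(z^v))$ contributes $f(z^v)^{\sgn\omega(v,m)}$ to $g$. The series $\vartheta_{p,\sQ}$ is the sum of the final monomials of these broken lines, and each of its coefficients is a finite sum.

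The completed quantum torus consists of the series supported on finitely many translates of $L^+\cup\{0\}$. For now we allow coefficients in $\Q(t^{1/D})$. Let $A$ be the algebra of families $f=(f_\sQ)$ of such series, indexed by generic points, in which $f_{\sQ'}=\Ad_g(f_\sQ)$ for $g$ the path-ordered product from $\sQ$ to $\sQ'$.

The following is known for general wall functions, see \cite{Man} and \cite[\S3.1 and the proof of Thm.~3.16]{DM}. We include the short argument.

\begin{prop}\label{prop:theta}
For $f\in A$ and $m\in L$, the coefficient $a_m(f)$ of $z^m$ in $f_\sQ$ is the same for all generic $\sQ$ sufficiently close to $m$. The family $\vartheta_p=(\vartheta_{p,\sQ})$ lies in $A$, and is the unique element with $a_m(\vartheta_p)=\delta_{mp}$ for all $m$. Every $f\in A$ equals $\sum_ma_m(f)\vartheta_m$.
\end{prop}

\begin{proof}
Only finitely many walls affect the coefficient of $z^m$. A wall $(\fd,g(z^v))$ with $m\in\fd$ commutes with every $z^{m-jv}$, so does not change this coefficient. This proves the first claim.

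In a fixed chart, $a_m(f)$ is the coefficient of $z^m$ plus a linear combination of the coefficients of $z^{m-v}$, $v\in L^+$. Hence $f$ is determined by the $a_m(f)$, and there is a unique $f$ with $a_m(f)=\delta_{mp}$.

For this $f$, follow the coefficient of $z^m$ inwards along the half-line $\sQ+\R_{\ge0}m$. It starts at $\delta_{mp}$, because the walls are cones. At each wall it increases by the $z^m$-terms of $\Ad_g(cz^{m'})$, where $cz^{m'}$ runs over the terms of $f$ just before the crossing with $m-m'\in L^+$. Broken lines satisfy the same recursion, by considering their last bend. So $f_\sQ=\vartheta_{p,\sQ}$ by induction on $m-p$. The last claim follows by comparing the $a_m$ of both sides.
\end{proof}

\begin{lem}\label{lem:equiv}
For any seed, the coefficients $c_{p,v,\sQ}$ are bar-invariant. They are all positive if and only if the theta basis is strongly positive. In that case the atomic elements of $A$ are the $t^a\vartheta_p$ with $a\in\frac1D\Z$.
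\end{lem}

\begin{proof}
Let $f\mapsto\bar f$ be the anti-automorphism which inverts $t$ and fixes each $z^m$. The group automorphism $g\mapsto\bar g^{-1}$ fixes each $\Psi_{t^{d_i}}(z^{v_i})$. By uniqueness of $\fD_S$, it fixes every path-ordered product $g$. So $\Ad_g$ commutes with $f\mapsto\bar f$, and $\bar\vartheta_p=\vartheta_p$ by Proposition \ref{prop:theta}.

Since $\alpha(p_1,p_2;p)=a_p(\vartheta_{p_1}\vartheta_{p_2})$, positivity of the $c_{p,v,\sQ}$ implies strong positivity. Conversely, fix $p$, $v=v_n$ and $\sQ$. Let $C$ be the component containing $\sQ$ of the complement of the hyperplanes $v_{n'}^\perp$ with $0<|n'|\le|n|$. Choose $p'\in L$ so deep inside $C$ that $C$ contains $p+p'+v$ and all these $p'+v_{n'}$. Then $\vartheta_{p',\sQ}=z^{p'}$ to order $|n|$ by Proposition \ref{prop:theta}, and so
\[
\alpha(p,p';p+p'+v)=t^{\omega(p+v,p')}c_{p,v,\sQ}.
\]

Finally, if $f$ is universally positive then every $a_m(f)$ is positive. When the theta functions are universally positive, the universally positive elements are thus exactly the nonzero positive combinations of theta functions. The description of the atomic elements follows.
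\end{proof}

\subsection{Main results for theta functions}

\begin{thm}\label{thm:coeff}
In case (1) of Theorem \ref{thm:scat}, every $c_{p,v,\sQ}$ has Lefschetz type. In cases (2) and (3), every $c_{p,v,\sQ}$ lies in $\N[t^{\pm1}]$.
\end{thm}

\begin{proof}
A given coefficient depends only on the equivalence class of the diagram to some finite order, so we may use the walls provided by Theorem \ref{thm:scat}. Walls crossed at the same point lie in the same hyperplane, so $\omega$ vanishes between their exponents. We may therefore apply Lemma \ref{lem:Ad} to them one at a time. It follows that $c_{p,v,\sQ}$ is a finite sum of products of polynomials $\chi_t(\Sym^j(V\otimes U_{r,h}))$, and these lie in $\N[t^{\pm1}]$.

In case (1) we have $h=1$, and $V$ and $U_{r,1}$ are $\SL_2$-modules graded by weight. The action preserves the parity in \eqref{eq:DME}. So each of these polynomials is a character of $\SL_2$, as in \cite[Lem.~3.5]{DM}.
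\end{proof}

The first statement is \cite[Conj.~3.13]{DM}.

\section{Quantum cluster algebras}\label{sec:cluster}

In this section $S$ is an $\sA$-seed, except in the proofs of Theorem \ref{thm:Lef} and Theorem \ref{thm:prime}(1)--(3). We identify $A$ with the completed initial quantum torus by taking $\sQ$ in the positive orthant.

\subsection{Cluster monomials}

Let $\mathcal O\subset\Q(t)$ be the local ring at $t=1$. The logarithms of the initial wall functions lie in the Lie algebra $\prod_{v\in L^+}(t-1)^{-1}\mathcal O z^v$, and hence so do those of all the wall functions. The wall-crossing automorphisms can therefore be specialized at $t=1$. The initial ones become $z^m\mapsto z^m(1+z^{v_i})^{m_i}$. By uniqueness, $\fD_S$ specializes to the cluster scattering diagram of \cite{GHKK}, and so the $\vartheta_p$ specialize to the classical theta functions.

We use the following facts from \cite[Cor.~3.9 and Thm.~4.9]{GHKK}. Each classical cluster $(x_1,\dots,x_N)$ has an associated basis $g_1,\dots,g_N$ of $L$, its $g$-vectors, and an associated open cone $C\subset L_\R$. Put $g(a)=\sum a_ig_i$. Then each cluster monomial $x^a$ is the classical theta function with label $g(a)$, and its expansion at $\sQ\in C$ is $z^{g(a)}$.

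As in \cite[\S4]{DM}, positivity allows us to lift such statements.

\begin{prop}\label{prop:cluster}
Suppose that every $c_{p,v,\sQ}$ is positive. Then in any quantum cluster, each normalized cluster monomial $X^a$ equals $\vartheta_{g(a)}$. For $\sQ\in C$, the chart at $\sQ$ sends $X^a$ to $z^{g(a)}$ for every $a\in\Z^N$.
\end{prop}

\begin{proof}
A positive bar-invariant Laurent polynomial which takes the value $0$ or $1$ at $t=1$ is constant. Hence $\vartheta_{g(a),\sQ}=z^{g(a)}$ whenever $x^a$ is a cluster monomial and $\sQ\in C$. Since the chart is an algebra isomorphism, it suffices to prove that $X_i=\vartheta_{g_i}$ for all $i$.

This holds in the initial cluster. Suppose that it holds in some cluster, and mutate at $k$. The new quantum cluster variable is $X_k'=X^a+X^{a'}$, where $a\neq a'$ are the exponents in the classical relation $x_k'=x^a+x^{a'}$ \cite[\S4]{BZ}. Its expansion at $\sQ\in C$ is thus $z^{g(a)}+z^{g(a')}$. If $g_k'$ is the new $g$-vector, then $\vartheta_{g_k',\sQ}$ specializes at $t=1$ to this binomial, and so equals it by the first sentence of the proof. Hence $X_k'=\vartheta_{g_k'}$.
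\end{proof}

\subsection{The obstruction to positivity}

We use the language of \S\ref{sec:local}, working to a sufficiently large order.

\begin{lem}\label{lem:half}
Suppose that $\epsilon\,\omega(v_k,v_i)\ge0$ for all $i$, where $\epsilon=\pm1$. Then on the open half-space $\epsilon\,\omega(v_k,\cdot)>0$, no facet function involves a monomial $z^{v_n}$ with $n_k>0$.
\end{lem}

\begin{proof}
Take a counterexample with $|n|$ minimal, and follow the half-line of (F3) from a general point of its facet. The half-line stays in the half-space. At each joint, compare the coefficients of $z^{v_n}$ in \eqref{eq:joint}. A product of two or more nonconstant terms would involve a smaller counterexample, so contributes nothing. The coefficient of $z^{v_n}$ is therefore constant along the half-line. It vanishes on the last facet, since $v_k^\perp$ misses the half-space. This is a contradiction.
\end{proof}

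\begin{prop}\label{prop:negative}
Suppose that $i$ and $j$ lie in the same connected component, and that neither of $d_i,d_j$ divides the other. Then some $c_{p,v,\sQ}$ is not positive.
\end{prop}

\begin{proof}
Relabel so that $i=1,2,\dots,l=j$ is a shortest path from $i$ to $j$. Put $w_1=v_1$ and $r_1=1$, and for $2\le k\le l$ put
\[
r_k=|\omega(w_{k-1},v_k)|/d_k,\qquad w_k=w_{k-1}+r_kv_k .
\]
The path has no chords, so $\omega(w_{k-1},v_k)=r_{k-1}\omega(v_{k-1},v_k)$ and each $r_k$ is a positive integer. By induction, $d_1$ divides $r_kd_k$ and $\omega(w_k,L)=d_1\Z$.

Suppose that some facet in $w_{k-1}^\perp$ carries a function $f=1+z^{w_{k-1}}/(d_1)_t+\cdots$. This holds for $k=2$. We claim that for $1\le b\le r_k$, some facet in $(w_{k-1}+bv_k)^\perp$ carries
\begin{equation}\label{eq:path}
1+\binom{r_k}{b}_{t^{d_k}}\frac{z^{w_{k-1}+bv_k}}{(d_1)_t}+\cdots,
\end{equation}
where the binomial coefficient is the bar-invariant one.

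By (F1) we may discard the indices outside $\{1,\dots,k\}$. Again by (F1), the function on $w_{k-1}^\perp$ is independent of the coordinate $\omega(v_k,\cdot)$. So the locus carrying $f$ crosses $v_k^\perp$ in a joint. By Lemma \ref{lem:half}, the only nontrivial factors on the left of \eqref{eq:joint} at this joint are $f$ and $\Psi=\Psi_{t^{d_k}}(z^{v_k})$. Hence the factors on the right other than $\Psi$ have product $\Ad_{\Psi^\epsilon}(f)$, with $\epsilon=\sgn\omega(v_k,w_{k-1})$. Comparing the terms linear in $w_{k-1}$ and using Lemma \ref{lem:Ad} gives \eqref{eq:path}.

Apply the claim with $b=r_k$ for $k<l$, and then with $b=1$ for $k=l$. For $v=w_{l-1}+v_l$ and $e=r_ld_l$, we obtain a facet $F\subset v^\perp$ carrying
\[
1+\frac{(e)_t}{(d_1)_t(d_l)_t}\,z^v+\cdots .
\]
Since $S$ is an $\sA$-seed, $\omega(v,L)=\delta\Z$ with $\delta=\gcd(d_1,d_l)$. Choose $p_0\in L$ with $\omega(v,p_0)=\delta$, choose $x\in F\cap L$, and let $p=p_0+Mx$ for a large integer $M$. Then $p+v$ lies in the chamber on the positive side of $F$, so $c_{p,v,\sQ}=0$ in that chamber by Proposition \ref{prop:theta}. In the chamber on the other side, \eqref{eq:Ad} gives
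\[
c_{p,v,\sQ}=\frac{(e)_t(\delta)_t}{(d_1)_t(d_l)_t}
=t^{d_1+d_l-e-\delta}\,\big(1-t^{2\delta}+\text{higher powers of }t\big),
\]
because $\delta$ is smaller than each of $d_1$, $d_l$ and $e$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:Lef}]
Apply Theorem \ref{thm:coeff} with every $P_i$ equal to $1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:prime} and \ref{thm:chain}, and of Corollary \ref{cor:Laurent}]
Under the hypotheses of Theorem \ref{thm:prime} or Theorem \ref{thm:chain}(2), the $c_{p,v,\sQ}$ lie in $\N[t^{\pm1}]$ by Theorem \ref{thm:coeff}. The theta functions are unitriangular with respect to the monomials, so they form a topological $\Z_t$-basis. Lemma \ref{lem:equiv} gives bar-invariance, strong positivity and atomicity. Proposition \ref{prop:cluster} and the discussion before it give conclusion (4) and Corollary \ref{cor:Laurent}.

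Theorem \ref{thm:chain}(1) follows from Proposition \ref{prop:negative} and Lemma \ref{lem:equiv}. If $\ell$ is not a prime power, write $\ell=d_1d_2$ with $d_1,d_2>1$ coprime. Take $L=\Z^2$, $\omega=\det$, $v_1=(0,-d_1)$ and $v_2=(d_2,0)$. This is a connected $\sA$-seed with lacing number $\ell$, and by Theorem \ref{thm:chain}(1) its theta basis is not strongly positive.
\end{proof}

\section{Reduction to two walls}\label{sec:red}

We return to the setting of \S\ref{sec:walls}. This section is an axiomatic version of the reductions in \cite[\S C.3]{GHKK} and \cite[\S5]{DM}. In place of their perturbation of the walls we follow the half-lines of (F3), which are the attractor flow lines of \cite{KS}.

For $n,n'\in\N^s$ write $\omega(n,n')=\omega(v_n,v_{n'})$, and introduce symbols with $y^ny^{n'}=t^{\omega(n,n')}y^{n+n'}$. Let $\sP$ be a set of pairs $(n,f)$ with $0\ne n\in\N^s$ and $f\in1+x\Q(t)[[x]]$. For $(n,f)\in\sP$ we call $f(y^n)$ a \textbf{$\sP$-factor} on the ray through $n$.

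\begin{dfn}
The set $\sP$ is \textbf{closed under scattering} if, for all $(n_1,f_1),(n_2,f_2)\in\sP$ with $\omega(n_1,n_2)>0$, there are pairs $(an_1+bn_2,f_{a,b})\in\sP$, for $a,b\ge1$, such that
\begin{equation}\label{eq:closed}
f_1(y^{n_1})f_2(y^{n_2})=f_2(y^{n_2})\Big(\prod_{a,b\ge1}f_{a,b}(y^{an_1+bn_2})\Big)f_1(y^{n_1}).
\end{equation}
Here and below, such products are ordered with $b/a$ decreasing from left to right.
\end{dfn}

\begin{lem}\label{lem:sort}
Let $\sP$ be closed under scattering, and work to order $k$. Consider a plane in $\R^s$ on which $\omega\ne0$. Let $\rho_1,\dots,\rho_l$ be the rays in it through vectors $n\in\N^s$ with $0<|n|\le k$, ordered so that $\omega(\rho_i,\rho_j)>0$ for $i<j$. If each $G_j$ is a finite product of $\sP$-factors on $\rho_j$, then
\[
G_1\cdots G_l=(G_lR_l)\cdots(G_1R_1),
\]
where each $R_j$ is again a finite product of $\sP$-factors on $\rho_j$.
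\end{lem}

\begin{proof}
Use \eqref{eq:closed} to move the factors on $\rho_l$ to the far left, one at a time, starting with the leftmost. Each exchange keeps both old factors. It creates finitely many new ones, which lie to the right of the moving factor and on rays $\rho_j$ with $j<l$. So this process terminates. Now do the same for $\rho_{l-1}$ in the remaining word, and so on. Factors on the same ray commute.
\end{proof}

\begin{prop}\label{prop:red}
Suppose that $\sP$ is closed under scattering and contains $(e_i,f_i)$ for each initial wall in \eqref{eq:Din}, where $e_i$ is the $i$th basis vector of $\N^s$. Then, to every finite order, $\Scat(\fD_{\mathrm{in}})$ is equivalent to a finite diagram whose wall functions are of the form $f(z^{v_n})$ with $(n,f)\in\sP$.
\end{prop}

\begin{proof}
\emph{Step 1.} Assume that the forms $\omega(v_i,\cdot)$ are linearly independent, and identify $y^n$ with $z^{v_n}$. We show by induction on the order $k$ that, for each facet $F\subset v_n^\perp$, the function $g_F$ is the initial function on $v_n^\perp$ (or $1$, if there is none) times a finite product of $\sP$-factors on the ray through $n$. There is nothing to prove for $k=0$.

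Follow the half-line of (F3) from a general point of $F$. The statement holds on its last facet, with the empty product. It is therefore enough to show that at each joint as in (F2), every $g_j^-$ is $g_j^+$ times a finite product of $\sP$-factors on the same ray.

By the statement to order $k-1$, we can write $g_j^+=G_jc_j$. Here $G_j$ is a finite product of $\sP$-factors on the $j$th ray, and $c_j-1$ is a term on that ray of order exactly $k$, possibly zero. To order $k$, the $c_j$ are central in the group. Lemma \ref{lem:sort} now gives
\[
g_1^+\cdots g_l^+=(g_l^+R_l)\cdots(g_1^+R_1).
\]
By \eqref{eq:joint} and uniqueness of the factors, $g_j^-=g_j^+R_j$. This completes the induction.

The required diagram consists of $\fD_{\mathrm{in}}$ together with the closures of the facets, each repeated once for each of its additional $\sP$-factors. If $v_n\in\bar F$, then the half-line never leaves $F$, and there are no additional factors. So the added walls are outgoing.

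\emph{Step 2.} In general, put $\tilde L=L\oplus\Z^s\oplus\Z^s$ and $\tilde v_i=(v_i,e_i,0)$, with the form
\[
\tilde\omega\big((m,n,\xi),(m',n',\xi')\big)=\omega(m,m')+n\cdot\xi'-n'\cdot\xi .
\]
Then $\tilde\omega(\tilde v_i,\tilde v_j)=\omega(v_i,v_j)$, and the forms $\tilde\omega(\tilde v_i,\cdot)$ are linearly independent. Step 1 gives a finite diagram in $\tilde L_\R$, whose cells are invariant under translation along the middle summand.

Pull this diagram back along $x\mapsto(x,0,\xi)$ for a generic $\xi\in\R^s$, and substitute $z^{v_n}$ for $z^{\tilde v_n}$. This map is transverse to all cells, so we obtain a consistent collection of polyhedral walls in $L_\R$. Replace each nonempty polyhedron, coming from a wall $\tilde\fd$, by its recession cone $\{x:(x,0,0)\in\tilde\fd\}$, and discard the cones of codimension at least two. The result is consistent, since its product around a generic loop equals the product of the polyhedral walls around a large dilate of that loop.

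If the recession cone of a wall with exponent $v_n$ contains $v_n$, then $(v_n,0,0)\in\tilde\fd$, and so $\tilde v_n\in\tilde\fd$. Hence the incoming walls are exactly those of $\fD_{\mathrm{in}}$. By uniqueness, we have obtained $\Scat(\fD_{\mathrm{in}})$ to the given order.
\end{proof}

\section{Equivariant Donaldson--Thomas invariants}\label{sec:DT}

This section proves the two-wall formula.

\begin{thm}\label{thm:two}
Fix $r\ge1$. For $a,b\ge1$ there are finite-dimensional representations $H_{a,b}$ of $S_a\times S_b\times\SL_2$, with all weights congruent to $rab+a+b+1$ modulo $2$, which have the following property. Suppose that $\omega(n_1,n_2)=rh$, and let $V_1,V_2$ be any spaces. Give $H_{a,b}$ the parity $rab$, place its weight $j$ part in degree $hj$, and put
\begin{equation}\label{eq:W}
W_{a,b}=\big(H_{a,b}\otimes V_1^{\otimes a}\otimes V_2^{\otimes b}\big)^{S_a\times S_b}.
\end{equation}
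Then
\[
\E_h(V_1;y^{n_1})\,\E_h(V_2;y^{n_2})=\E_h(V_2;y^{n_2})\Big(\prod_{a,b\ge1}\E_h(W_{a,b};y^{an_1+bn_2})\Big)\E_h(V_1;y^{n_1}).
\]
\end{thm}

\subsection{Thin representations of bipartite quivers}

A \textbf{coloured set} is a finite set $I=I_1\sqcup I_2$. Its type is $(a,b)=(|I_1|,|I_2|)$, and if it is nonempty its slope is $\mu(I)=a/(a+b)$. Let $\Gamma_I$ be the quiver with $r$ arrows from each vertex of $I_1$ to each vertex of $I_2$. The slope of a representation of $\Gamma_I$ is the proportion of its dimension which lies over $I_1$. This defines a notion of semistability, in which subrepresentations may not have larger slope.

The stack of representations with dimension one at every vertex is
\[
\fM_I=\big[\C^{rab}/(\C^*)^I\big],\qquad\dim\fM_I=rab-a-b .
\]
Let $\fM_I^\sst$ be its semistable locus, with coarse moduli space $X_I$. Since $\Gamma_I$ is acyclic, $X_I$ is projective. Taking complex coefficients, define
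\[
\sH_I=H^*(\fM_I)[\dim\fM_I],\qquad
\sH_I^\sst=H^*(\fM_I^\sst)[\dim\fM_I],\qquad
T=H^*(B\C^*)[-1].
\]
If there is a stable representation in $\fM_I$, then $X_I$ is irreducible of dimension $rab-a-b+1$, and we put $\BPS_I=IH^*(X_I)[\dim X_I]$. Otherwise we put $\BPS_I=0$. All these constructions are functorial for colour-preserving bijections.

Define $H_{a,b}=\BPS_I$ for the standard coloured set of type $(a,b)$. The sum of the $(S_a\times S_b)$-translates of an ample class on $X_I$ is ample and invariant. By hard Lefschetz for intersection cohomology \cite{BBD}, it determines an action of $\SL_2$ on $H_{a,b}$ which commutes with $S_a\times S_b$ and whose weights are the degrees. The group $H^*(\fM_I^\sst)$ vanishes in odd degrees, and the degrees of $\BPS_I$ are congruent to $rab+a+b+1$ modulo $2$ \cite[Cor.~6.4 and Lem.~6.13]{DM}.

\subsection{Wall-crossing and integrality}

\begin{lem}\label{lem:HN}
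There is an isomorphism of graded $(S_a\times S_b)$-modules
\[
\sH_I\cong\bigoplus_{\substack{I=J_1\sqcup\dots\sqcup J_l\\ \mu(J_1)>\dots>\mu(J_l)}}
\sH^\sst_{J_1}\otimes\dots\otimes\sH^\sst_{J_l}\Big[-r\sum_{i<j}(a_ib_j-a_jb_i)\Big],
\]
where $J_i$ has type $(a_i,b_i)$.
\end{lem}

\begin{proof}
The sum is indexed by the Harder--Narasimhan strata of $\fM_I$. On the stratum for $(J_1,\dots,J_l)$, the restriction to each $J_i$ is semistable, the arrows from $J_i$ to $J_j$ vanish for $i<j$, and the other arrows are arbitrary. So the stratum is a vector bundle over $\prod_i\fM^\sst_{J_i}$, and has codimension $r\sum_{i<j}a_ib_j$.

Group the strata according to the sequence of types $(a_i,b_i)$. This gives a filtration of $\fM_I$ by invariant open substacks. All the strata have even cohomology, so the Gysin sequences break into short exact sequences of $(S_a\times S_b)$-modules, and these split. After normalization, the contribution of a stratum is raised in degree by $2r\sum_{i<j}a_ib_j-r\sum_{i\ne j}a_ib_j$, as claimed.
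\end{proof}

We need the PBW theorem of Davison and Meinhardt for the zero potential. In its statement, $\sH^\sst_d$ and $\BPS_d$ are defined as above for an arbitrary dimension vector $d$.

\begin{thm}[{\cite[Thm.~C]{DMe}}]\label{thm:PBW}
Suppose that the Euler form $\langle\cdot,\cdot\rangle$ of a quiver is symmetric on the dimension vectors of slope $\mu$. For such $d$, embed $\BPS_d\otimes T$ in $\sH_d^\sst$ using the lowest step of the perverse filtration over the coarse moduli space and multiplication by the first Chern class of the determinant line bundle. Then Hall multiplication maps the symmetric tensors in $\bigoplus_{l\geq0}(\bigoplus_d\BPS_d\otimes T)^{\otimes l}$ isomorphically onto $\C\oplus\bigoplus_d\sH_d^\sst$. Here the symmetry is
\[
\alpha\otimes\alpha'\longmapsto(-1)^{|\alpha||\alpha'|+\langle d,d'\rangle+\langle d,d\rangle\langle d',d'\rangle}\,\alpha'\otimes\alpha
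\]
for classes $\alpha,\alpha'$ with dimension vectors $d,d'$ and degrees $|\alpha|,|\alpha'|$.
\end{thm}

The equivariance used in the next proof was observed for star-shaped quivers in \cite[Lem.~4.1]{T1}.

\begin{lem}\label{lem:PBW}
Let $T$ be even, and let $\BPS_J$ have parity $ra'b'$ when $J$ has type $(a',b')$. Then there is an isomorphism of graded $(S_a\times S_b)$-modules
\[
\sH_I^\sst\cong\bigoplus_{l\ge1}\Bigg(\bigoplus_{\substack{I=J_1\sqcup\dots\sqcup J_l\\ \mu(J_i)=\mu(I)}}\ \bigotimes_{i=1}^l\big(\BPS_{J_i}\otimes T\big)\Bigg)^{S_l},
\]
where $S_l$ reorders the factors with the Koszul signs for these parities.
\end{lem}

\begin{proof}
For dimension vectors of $\Gamma_I$ with total dimensions $(a',b')$ and $(a'',b'')$ over $(I_1,I_2)$, the antisymmetrized Euler form is $\pm r(a'b''-a''b')$. This vanishes when the slopes agree, so Theorem \ref{thm:PBW} applies. Take its component of dimension vector $(1,\dots,1)$, whose decompositions correspond to set partitions of $I$.

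The group $S_a\times S_b$ acts by automorphisms of $\Gamma_I$ which preserve the slope. It therefore preserves the perverse filtrations, the determinant line bundles and the correspondences defining Hall multiplication. So the isomorphism is equivariant.

It remains to compare signs. Since $|\alpha|\equiv\langle d,d\rangle$ modulo $2$, the sign in Theorem \ref{thm:PBW} is $(-1)^{\langle d,d'\rangle}$. Disjoint subsets of equal slope have types $k(a_0,b_0)$ and $k'(a_0,b_0)$, and for them
\[
\langle d,d'\rangle=-rkk'a_0b_0\equiv(rk^2a_0b_0)(rk'^2a_0b_0)\pmod 2 .
\]
This is the product of their parities.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}

Multiply all the degrees in $\sH_I$, $\sH_I^\sst$, $\BPS_I$ and $T$ by $h$. These graded vector spaces are bounded below and finite-dimensional in each degree, so $\chi_t$ and \eqref{eq:Sym} make sense for them in $\Q((t))$. We now have $\psi_k(T)=t^{hk}+t^{3hk}+\dots=-1/(hk)_t$. So for every space $V$,
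\begin{equation}\label{eq:Einv}
\sum_{j\ge0}\chi_t\big(\Sym^j(V\otimes T)\big)x^j=\E_h(V;x)^{-1}.
\end{equation}

Let $M$ be a functor from coloured sets and their bijections to graded super vector spaces. Define
\[
M(V)_{a,b}=\big(M_{a,b}\otimes V_1^{\otimes a}\otimes V_2^{\otimes b}\big)^{S_a\times S_b},\qquad
Z(M)=\sum_{a,b\geq0}\chi_t\big(M(V)_{a,b}\big)\,y^{an_1+bn_2}.
\]
The series $Z(M)$ does not depend on the parities of the $M_{a,b}$. By Frobenius reciprocity, $M\mapsto M(V)$ takes the product $(M\cdot M')_I=\bigoplus_{I=J\sqcup J'}M_J\otimes M'_{J'}$ to the tensor product, compatibly with the symmetries of the two products.

Let $\sH^\mu$ be the restriction of $\sH^\sst$ to coloured sets which are empty or have slope $\mu$. Extend the definition \eqref{eq:W} to all $(a,b)\ne(0,0)$. When $ab=0$, a stable representation exists only if $a+b=1$. So $W_{1,0}=V_1$ and $W_{0,1}=V_2$, while the other new spaces vanish. Lemma \ref{lem:PBW} gives
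\[
\sH^\mu(V)\cong\Sym\Big(\bigoplus_{a/(a+b)=\mu}W_{a,b}\otimes T\Big).
\]
By \eqref{eq:Einv}, it follows that
\begin{equation}\label{eq:Zmu}
Z(\sH^\mu)=\prod_{a/(a+b)=\mu}\E_h(W_{a,b};y^{an_1+bn_2})^{-1}.
\end{equation}

We have $\omega(a_in_1+b_in_2,\,a_jn_1+b_jn_2)=hr(a_ib_j-a_jb_i)$. So the shifts in Lemma \ref{lem:HN} are exactly those produced by multiplication in the quantum torus, and
\begin{equation}\label{eq:ZHN}
Z(\sH)=\prod_{\mu\text{ decreasing}}Z(\sH^\mu).
\end{equation}

Finally, $\sH_I$ is $T^{\otimes I}$, with the permutation action and with all degrees lowered by $hrab$. Since $y^{bn_2}y^{an_1}=t^{-hrab}y^{an_1+bn_2}$, this gives
\begin{align*}
Z(\sH)&=\sum_{a,b}\chi_t\big(\Sym^a(V_1\otimes T)\big)\,\chi_t\big(\Sym^b(V_2\otimes T)\big)\,y^{bn_2}y^{an_1}\\
&=\E_h(V_2;y^{n_2})^{-1}\,\E_h(V_1;y^{n_1})^{-1}.
\end{align*}
Substitute this and \eqref{eq:Zmu} into \eqref{eq:ZHN}, and invert both sides. \qed

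\begin{eg}
Let $r=h=1$. The moduli space of type $(1,b)$ is a point, and that of type $(2,2)$ is $\mathbb P^1$. Hence
\[
\chi_t(W_{1,b})=\chi_t(V_1\otimes\Sym^bV_2),\qquad
\chi_t(W_{2,2})=[2]_t\,\chi_t(\Sym^2V_1\otimes\Sym^2V_2).
\]
If $V_1=\Pi$ and $V_2$ is an even line in degree $-1$, these equal $t^{-b}$ and $0$. This agrees with the values computed in \cite[Ex.~7.9]{DM} from a quiver with a loop.
\end{eg}

\section{The two-wall cases}\label{sec:two}

We now prove Theorem \ref{thm:scat}. In each case we exhibit a set $\sP$ which contains the initial data and is closed under scattering, and then apply Proposition \ref{prop:red}.

\subsection{Preservation of Lefschetz type}

\begin{proof}[Proof of Theorem \ref{thm:scat}(1)]
Let $\sP$ consist of the pairs $(n,\E_1(V;\cdot))$, where $V$ is an $\SL_2$-module graded by weight whose weight $j$ part has parity $j+1$. By \eqref{eq:DME}, these series are exactly the $\mathbb E(-P(t)x)$ with $P$ of Lefschetz type.

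Given two such pairs, apply Theorem \ref{thm:two} with $h=1$ and $r=\omega(n_1,n_2)$. The diagonal action of $\SL_2$ on $H_{a,b}\otimes V_1^{\otimes a}\otimes V_2^{\otimes b}$ commutes with $S_a\times S_b$. So $W_{a,b}$ is an $\SL_2$-module graded by weight. A tensor whose factors have weights $j,j_1,\dots,j_{a+b}$ has parity
\[
rab+\sum_{i=1}^{a+b}(j_i+1)\equiv j+\sum_{i=1}^{a+b}j_i+1\pmod2,
\]
since $j\equiv rab+a+b+1$. Thus $\sP$ is closed under scattering.
\end{proof}

\subsection{Lowering the level}

Write $\mathbb S_\lambda$ for the Schur functor of a partition $\lambda$. For $m'=m$, the next lemma is due to Berkovich and Warnaar \cite{BW}, who extend results of Haiman and Andrews; see also \cite[Lem.~2.1]{T1}. The proof in general is the same.

\begin{lem}\label{lem:div}
Let $\lambda$ be a partition of $a$, let $m'$ divide $m$, and put $g=\gcd(a,m')$. Then there is an even space $C_\lambda$ such that
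\[
\mathbb S_\lambda(U_{m,h})\cong C_\lambda\otimes U_{m'/g,\,gh}.
\]
Consequently $\E_{m'h}(\mathbb S_\lambda(U_{m,h})\otimes V;x)=\E_{gh}(C_\lambda\otimes V;x)$ for every space $V$.
\end{lem}

\begin{proof}
We may assume that $\mathbb S_\lambda(U_{m,h})\neq0$. Put $q=t^{2h}$, and let $\sigma(q)$ be the Schur polynomial $s_\lambda(1,q,\dots,q^{m-1})$ divided by its lowest power of $q$. We must show that
\[
c(q)=\sigma(q)\,\frac{1-q^g}{1-q^{m'}}
\]
lies in $\N[q]$.

Suppose that $\zeta^{m'}=1$ and $\zeta^g\ne1$, so that $\zeta^a\ne1$. Multiplication by $\zeta$ permutes the list $1,\zeta,\dots,\zeta^{m-1}$. Since $s_\lambda$ is symmetric and homogeneous of degree $a$, it vanishes on this list. Hence $c(q)\in\Z[q]$.

Up to a power of $q^{1/2}$, the polynomial $\sigma$ is the character of an $\SL_2$-module whose weights all have the same parity. So it is palindromic and unimodal, say of degree $e$. The coefficients of $(1-q)\sigma(q)$ are thus non-negative in degrees at most $e/2$. The same is then true of
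\[
c(q)=(1-q)\sigma(q)\cdot(1+q+\dots+q^{g-1})(1+q^{m'}+q^{2m'}+\cdots).
\]
But $c$ is palindromic of degree at most $e$, so all its coefficients are non-negative. The last claim follows from \eqref{eq:level}.
\end{proof}

\subsection{Preservation of positivity}

\begin{proof}[Proof of Theorem \ref{thm:scat}(2)]
Let $d=\gcd(d_1,\dots,d_s)$, and let $\pi$ be a prime of which $\ell(S)$ is a power. Let $\sP$ consist of the pairs $(n,\E_h(V;\cdot))$, where $V$ is any space and
\[
h\in\{d,d\pi,d\pi^2,\dots\},\qquad\omega(v_n,L)\subset h\Z .
\]
Each $d_i/d$ divides $\ell(S)$, so $\sP$ contains the initial data.

Take two pairs $(n_i,\E_{h_i}(V_i;\cdot))$ in $\sP$ with $\omega(n_1,n_2)>0$. One of the levels divides the other. Suppose that $h_2=mh_1$; in the other case one exchanges the roles of $a$ and $b$ below. By \eqref{eq:level}, the first series equals $\E_{h_2}(V_1\otimes U_{m,h_1};\cdot)$. Since $h_2$ divides $\omega(n_1,n_2)$, Theorem \ref{thm:two} applies at level $h_2$, and gives
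\[
W_{a,b}=\big(H_{a,b}\otimes(V_1\otimes U_{m,h_1})^{\otimes a}\otimes V_2^{\otimes b}\big)^{S_a\times S_b}
\cong\bigoplus_{\lambda\vdash a}\mathbb S_\lambda(U_{m,h_1})\otimes W_\lambda
\]
for some spaces $W_\lambda$. The decomposition is Schur--Weyl duality for $U_{m,h_1}^{\otimes a}$. Lemma \ref{lem:div} with $m'=m$ now gives
\[
\E_{h_2}(W_{a,b};x)=\E_h\Big(\bigoplus_{\lambda\vdash a}C_\lambda\otimes W_\lambda;x\Big),\qquad h=\gcd(a,m)\,h_1 .
\]
As $m$ is a power of $\pi$, so is $h/d$. Moreover $h$ divides both $ah_1$ and $h_2$, so $\omega(av_{n_1}+bv_{n_2},L)\subset h\Z$. Thus $\sP$ is closed under scattering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scat}(3)]
This time we scatter at a single level and lower the levels only at the end. Order the indices so that $d_1\mid d_2\mid\dots\mid d_s$, and put $U_i=U_{d_s/d_i,\,d_i}$. Say that a space has \textbf{type} $n\in\N^s$ if it is a finite direct sum of spaces
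\begin{equation}\label{eq:type}
\mathbb S_{\lambda_1}(U_1)\otimes\dots\otimes\mathbb S_{\lambda_s}(U_s)\otimes V',\qquad|\lambda_i|=n_i,
\end{equation}
with $V'$ arbitrary. Let $\sP$ consist of the pairs $(n,\E_{d_s}(V;\cdot))$ with $V$ of type $n$. It contains the initial data by \eqref{eq:level}.

By hypothesis, Theorem \ref{thm:two} applies at level $d_s$ to any two members of $\sP$ whose vectors $n,n'$ satisfy $\omega(n,n')>0$. The group $\prod_i\GL(U_i)$ acts on the two incoming spaces, and hence on the space \eqref{eq:W}. The latter representation is polynomial of multidegree $an+bn'$. Decomposing it into irreducibles shows that $W_{a,b}$ has type $an+bn'$. So $\sP$ is closed under scattering.

By Proposition \ref{prop:red}, and since $\E_{d_s}$ takes direct sums to products, it remains to rewrite $\E_{d_s}(V;z^{v_n})$ for $V$ as in \eqref{eq:type}. Put $h_{s+1}=d_s$ and $h_i=\gcd(h_{i+1},n_id_i)$. Because the $d_i$ form a chain, we have $d_i\mid h_{i+1}\mid d_s$. For $i=s,s-1,\dots,1$ in turn, apply Lemma \ref{lem:div} to $\mathbb S_{\lambda_i}(U_i)$ with $h=d_i$, $m=d_s/d_i$ and $m'=h_{i+1}/d_i$. This lowers the level from $h_{i+1}$ to $h_i$ and leaves the other Schur factors unchanged. The final level $h_1$ divides every $n_id_i$, so $\omega(v_n,L)\subset h_1\Z$.
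\end{proof}

These arguments do not prove Conjecture \ref{conj:chain}. Walls of levels $1$ and $6$ produce walls of levels $2$ and $3$, and the class of all walls of those two levels does not preserve positivity, by Proposition \ref{prop:negative}. A proof would have to use more information about the spaces which actually occur.

\begin{thebibliography}{GHKK}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BW]{BW} A.~Berkovich and S.~O.~Warnaar, \emph{Positivity preserving transformations for $q$-binomial coefficients}, Trans. Amer. Math. Soc. \textbf{357} (2005), arXiv:math/0302320.

\bibitem[BZ]{BZ} A.~Berenstein and A.~Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. \textbf{195} (2005).

\bibitem[CFM]{CFM} M.-W.~M.~Cheung, J.~B.~Fr\'ias-Medina and T.~Magee, \emph{Quantization of deformed cluster Poisson varieties}, arXiv:2007.02479.

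\bibitem[Da1]{Dav18} B.~Davison, \emph{Positivity for quantum cluster algebras}, Ann. of Math. \textbf{187} (2018).

\bibitem[Da2]{Dav26} B.~Davison, \emph{BPS cohomology in geometry and representation theory}, arXiv:2601.08004.

\bibitem[DM]{DM} B.~Davison and T.~Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. \textbf{226} (2021), arXiv:1910.12915.

\bibitem[DMe]{DMe} B.~Davison and S.~Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. \textbf{221} (2020), arXiv:1601.02479.

\bibitem[FL]{FL} J.~Fei and T.~Liu, \emph{Common crystal lattices and upper global bases for quantum cluster algebras}, arXiv:2611.38705.

\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

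\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, Lect. Notes Unione Mat. Ital. \textbf{15}, Springer, 2014, 197--308.

\bibitem[LLRZ]{LLRZ} K.~Lee, L.~Li, D.~Rupel and A.~Zelevinsky, \emph{Greedy bases in rank 2 quantum cluster algebras}, Proc. Natl. Acad. Sci. USA \textbf{111} (2014), arXiv:1405.2311.

\bibitem[Man]{Man} T.~Mandel, \emph{Scattering diagrams, theta functions, and refined tropical curve counts}, J. Lond. Math. Soc. \textbf{104} (2021).

\bibitem[MPS]{MPS} J.~Manschot, B.~Pioline and A.~Sen, \emph{Wall crossing from Boltzmann black hole halos}, J. High Energy Phys. (2011), no.~7, 059.

\bibitem[MR]{MR} S.~Meinhardt and M.~Reineke, \emph{Donaldson--Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. \textbf{754} (2019), 143--178.

\bibitem[MoR]{MoR} S.~Mozgovoy and M.~Reineke, \emph{Abelian quiver invariants and marginal wall-crossing}, arXiv:1212.0410.

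\bibitem[Nak]{Nak} T.~Nakanishi, \emph{Pentagon relation in quantum cluster scattering diagrams}, arXiv:2202.01588.

\bibitem[Ta1]{T1} Q.~Tang, \emph{A note on universal positivity of rank-two quantum greedy elements}, arXiv:2609.37452.

\bibitem[Ta2]{T2} Q.~Tang, \emph{Quantum Laurent positivity in rank three}, arXiv:2609.30387.

\end{thebibliography}

\end{document}
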